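# Optimal Wide-Sense Nonblocking Multicast Networks using Linear Programming Duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** A multicast switching network is wide-sense nonblocking if some on-line algorithm serves every request without moving an existing route. We determine the cost of this property at every depth. For all $2\le k\le\log_2N$, the smallest such network with $N$ inputs, $N$ outputs and depth at most $k$ has
$$\Theta\big(k\,N^{1+1/k}(\log N)^{1/k}\big)$$
crosspoints, with constants independent of $k$. The best previous upper bound, proved for fixed $k$ by Feldman, Friedman and Pippenger in 1988, was $O(N^{1+1/k}(\log N)^{1-1/k})$. Our routing algorithm keeps every dual solution of a family of reservation programs expensive. A cheap dual solution of a routing program shows that no network does better.

We also determine the cost of the same property in the 3-stage Clos architecture. Yang and Masson showed in 1991 that $O(n\log r/\log\log r)$ middle crossbars suffice for multicast, and later that certain routing strategies need this many. We prove that every routing algorithm needs this many when $n\ge\log r/\log\log r$.

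## 1 Introduction

The cost of a switching network is measured by its size, the number of crosspoints, and by its depth, the number of crosspoints on a longest route. For rearrangeable unicast networks of fixed depth $k$, Pippenger and Yao [8] proved that size $\Omega(N^{1+1/k})$ is necessary and $O(N^{1+1/k}(\log N)^{1/k})$ is sufficient. Dolev, Dwork, Pippenger and Wigderson [5] obtained $O((N\log N)^{1+1/k})$ for rearrangeable multicast networks.

On-line routing is harder, because requests come and go and routes cannot be moved. Feldman, Friedman and Pippenger [6] built wide-sense nonblocking multicast networks of size $O(N^{1+1/k}(\log N)^{1-1/k})$ for fixed $k$, and of size $O(N\log N)$ at logarithmic depth. Later work, including [1, 3], has made path finding faster. To our knowledge the size bound of [6] has not been improved, and the trade-off between size and depth has remained open.

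The analogous question for the Clos network [4] asks for the number of middle crossbars. Yang and Masson [10] showed that $O(n\log r/\log\log r)$ suffice for multicast. They proved a matching bound for several particular routing strategies [11], which leaves open whether a better strategy exists.

Ngo, Rudra, Le and Nguyen [7] analyze a given network by expressing blocking as a linear program (LP) and certifying a bound with a dual solution. We phrase two of our arguments in their LP terms, with the network and the algorithm yet to be chosen.

- To avoid blocking, we write LPs that reserve capacity for possible future requests. A cheap dual solution exhibits requests that can no longer be served. The algorithm keeps all dual solutions expensive, and complementary slackness shows that many moves preserve this invariant.
- To force blocking, we write the routing LP of an arbitrary network and construct a cheap dual solution.

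Our main result is the complete size–depth trade-off for wide-sense nonblocking multicast networks (Theorem 5.4). The construction improves on [6] for every fixed $k\ge3$, and it loses only an absolute constant when $k$ grows with $N$. In [6], each of $k-1$ stages multiplies the number of choices by a logarithmic factor. We pay that factor once for a whole block of stages, and give the other stages of the block only eight choices each. Our second result is that the Yang–Masson bound is optimal for all routing algorithms (Corollary 3.3). Its proof is a direct adversary argument.

Several ingredients are borrowed. Safe states, the union of tight sets and the layout by nested output windows appear in [6]. Reserving capacity for endangered requests is used in [3]. Charging a route for the degrees of its vertices follows [8]. An adversary that retains only its most harmful requests is familiar from on-line load balancing [2].

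Section 2 fixes the models, and Section 3 treats Clos networks. Section 4 constructs networks of every depth, and Section 5 proves them optimal.

## 2 Preliminaries

We write $[j]=\{1,\dots,j\}$ and $\lg=\log_2$. All implied constants are absolute.

### 2.1 Traffic models

In the *closed* $f$-cast model, a request consists of an idle input and at most $f$ idle outputs. It arrives and departs as a whole. In the *open* model, a request $(a,b)$ adds an idle output $b$ to the multicast tree of an arbitrary input $a$, and each output may leave on its own. An algorithm for the open model also serves the closed model.

A network is *wide-sense nonblocking* (WSNB) if some algorithm serves every sequence of arrivals and departures without rerouting. It is *rearrangeably nonblocking* (RNB) if every bijection from inputs to outputs can be realized by disjoint routes. In either model, WSNB implies RNB.

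### 2.2 Clos networks

The network $C(n,m,r)$ has $r$ input crossbars with $n$ inputs each, $m$ middle crossbars, and $r$ output crossbars with $n$ outputs each. One link joins each middle crossbar to each input crossbar and to each output crossbar. Every crossbar can fan out, and a link carries at most one request. Let $M(n,r,f)$ be the least $m$ for which $C(n,m,r)$ is WSNB in the closed $f$-cast model.

### 2.3 Networks of given depth

A general network is a directed acyclic graph with $N$ sources designated as inputs and $N$ sinks designated as outputs. Its *size* is its number of edges. Its *depth* is the largest number of edges on an input–output path. The active routes must form vertex-disjoint trees rooted at inputs.

Among networks of depth at most $k$, let $\mathrm{wsnb}(N,k)$ be the least size of one that is WSNB in the open model. Let $\mathrm{rnb}(N,k)$ be the least size of one that is RNB.

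## 3 Results on multicast Clos networks

### 3.1 A classic sufficient condition

**Example 3.1 (Yang and Masson [10]).** For every positive integer $x$, the condition $m>(n-1)(x+f^{1/x})$ is sufficient.

Indeed, route each request through at most $x$ middle crossbars. A new request can then reach $m'>(n-1)f^{1/x}$ middle crossbars, and each of its destination crossbars has at most $n-1$ busy links. By averaging, some reachable middle crossbar serves all but a fraction $(n-1)/m'$ of the destinations not yet served. After $x$ such choices, fewer than one destination remains.

Any $n$ reachable middle crossbars also serve all destinations. Hence $m\ge n^2$ is sufficient as well.

### 3.2 A necessary condition for every routing algorithm

**Theorem 3.2.** *Let $x\le\tau<n/2$ be positive integers, and put $\Phi=(14xn/\tau)^x$. If $f\ge\Phi$ and $r\ge3\Phi^6$, then $M(n,r,f)>(x+1)(n-2\tau)$.*

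*Proof.* Suppose that $m\le(x+1)(n-2\tau)$ and that some algorithm never blocks.

Split the middle crossbars into groups of size at most $\lfloor\tau/x\rfloor$. Since $\lfloor\tau/x\rfloor\ge\tau/(2x)$, at most $5x^2n/\tau$ groups are needed. Let $T_1,\dots,T_F$ be the unions of $x$ groups (just one set if there are fewer than $x$ groups). Then $|T_t|\le\tau$ and $F\le(5exn/\tau)^x\le\Phi$. Every set of at most $x$ middle crossbars lies in some $T_t$. Put $\beta=\lceil\tau/F\rceil$.

**The invariant.** The adversary plays in rounds, starting from the empty network. Between rounds it maintains the following.

- The active requests are partitioned into *bundles*. A bundle consists of $\beta$ requests from one input crossbar to the same $F$ output crossbars. One of these $F$ crossbars is its *owner*.
- Each owner has a *type* $t\in[F]$. The only requests reaching it are those in its own bundles, and they reach it through $T_t$.
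- Let $s(t,\ell)$ be the number of owners of type $t$ with exactly $\ell$ bundles. Then $s(t,\ell)\le F^2+1$.

An owner with $\ell$ bundles uses $\ell\beta$ distinct links from $T_t$. Hence $\ell\beta\le\tau$ and $\ell\le F$, so there are only $F^2$ counters $s(t,\ell)$. There are at most $F^3(F^2+1)\le2F^5$ bundles. As $r\ge3F^6$, at least one input crossbar and at least $F$ output crossbars are completely idle.

**One round.** Choose $h\in\{0,\dots,F^2\}$ such that no counter equals $h+1$. For each $t$, let $\ell_t$ be the largest $\ell$ with $s(t,\ell)\ge h+2$, and let $O_t$ be an owner of type $t$ with $\ell_t$ bundles. If there is no such $\ell$, put $\ell_t=0$ and let $O_t$ be an idle output crossbar, distinct for different $t$.

From an idle input crossbar, issue $n-\tau$ requests, each to one output in each of $O_1,\dots,O_F$. This is legal because each $O_t$ has at most $\tau$ busy outputs. The input crossbar has $m$ links, so at most $m/(x+1)\le n-2\tau$ of the requests use more than $x$ middle crossbars. Each of the remaining requests, at least $\tau$ in number, is routed entirely within some $T_t$. Therefore some $T_{t^*}$ carries $\beta$ of them entirely.

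Keep these $\beta$ requests as a new bundle owned by $O_{t^*}$, with type $t^*$. Release the other new requests, and release all bundles owned by the $O_t$ with $t\ne t^*$. The first two invariants hold again, so in particular $\ell_{t^*}+1\le F$.

**Progress.** By the choice of $h$ and $\ell_{t^*}$, the counter $s(t^*,\ell_{t^*}+1)$ was at most $h$. It increases by one, so the third invariant holds too. At most $F$ other counters change, and each decreases by one from a value of at least $h+2$. Consider
$$\Psi=\sum_{t,\ell}(F+1)^{-s(t,\ell)}.$$
The increased counter lowers $\Psi$ by at least $F(F+1)^{-h-1}$. Each decreased counter raises it by less than $(F+1)^{-h-1}$. Thus $\Psi$ strictly decreases in every round. It takes only finitely many values, yet the adversary can play forever. This is a contradiction. ∎

**Corollary 3.3.** *Let $\lambda=\ln f/\ln\ln f$. For all $n$ and all $16\le f\le r$,*
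$$M(n,r,f)=\Theta\big(n\min\{n,\lambda\}\big).$$
*Moreover, if $f\to\infty$, $n/\lambda\to\infty$ and $r\ge f^7$, then $M(n,r,f)=(1+o(1))\,n\lambda$.*

*Proof.* For the upper bound, use Example 3.1 with $x=\lceil2\lambda\rceil$, or the bound $n^2$.

For the lower bound, put $\tau=\lfloor n/3\rfloor$ and $x=\min\{\tau,\lfloor\lambda/33\rfloor\}$. If $x=0$, the trivial bound $M\ge n$ suffices. Otherwise $\Phi\le(70x)^x$, so $\ln(3\Phi^6)\le33x\ln\ln f\le\ln f$. Theorem 3.2 then gives $M>(x+1)n/3$.

For the last assertion, fix a small $\epsilon>0$. With $x=\lceil(1+\epsilon)\lambda\rceil$ we have $f^{1/x}=o(\lambda)$, so $M\le(1+\epsilon+o(1))n\lambda$. With $\tau=\lfloor\epsilon n\rfloor$ and $x=\lfloor(1-\epsilon)\lambda\rfloor$ we have $\ln\Phi\le(1-\epsilon+o(1))\ln f$. Theorem 3.2 then gives $M>(1-\epsilon)(1-2\epsilon)n\lambda$. ∎

Unrestricted multicast has the same requirement as $f=r$, because an output crossbar can fan a signal out to all of its outputs.

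## 4 Analyzing wide-sense nonblocking multicast networks of given depth

A vertex with only eight successors cannot be guaranteed a free one. We therefore carry many candidate routes from stage to stage and allow some of them to die. Fictitious resources, called tokens, account for the candidates that die.

### 4.1 Setting up the reservation program and its dual

A *reservation system* consists of finite sets of *clients*, *cells* and *tokens*, together with positive integers $\theta$ and $q$. Each client $u$ has a set $\Gamma(u)$ of cells and a set $T(u)$ of tokens. For a set $Y$ of clients, $\Gamma(Y)$ and $T(Y)$ denote the corresponding unions. Call $Y$ *small* if $\theta|Y|\le4q$. The system is *expanding* if
$$|\Gamma(Y)|+|T(Y)|\ge\tfrac32\,\theta|Y|\qquad\text{for every small }Y.\tag{1}$$

In a *state*, each cell $v$ is either free or owned by one client $u$ with $v\in\Gamma(u)$. Tokens are never owned. Let $A(u)$ consist of $T(u)$ and the cells of $\Gamma(u)$ that are free or owned by $u$. Put $A(Y)=\bigcup_{u\in Y}A(u)$.

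The reservation program $\mathrm{LP}(Y)$ has a variable $x_{u,v}\ge0$ for each $u\in Y$ and $v\in A(u)$:
$$\max\sum_{u,v}x_{u,v}\quad\text{s.t.}\quad\sum_vx_{u,v}\le\theta\ \ (u\in Y),\qquad\sum_ux_{u,v}\le1\ \ (v\in A(Y)).$$
Its dual is
$$\min\ \theta\sum_u\alpha_u+\sum_v\beta_v\quad\text{s.t.}\quad\alpha_u+\beta_v\ge1\ \ (u\in Y,\ v\in A(u)),\qquad\alpha,\beta\ge0.$$
The constraint matrix is totally unimodular, so the dual has a $0/1$ optimum. The common value is therefore
$$\min_{X\subseteq Y}\big(\theta|Y\setminus X|+|A(X)|\big).$$

Call a state *safe* if $\mathrm{LP}(Y)$ has value $\theta|Y|$ for every small $Y$. By duality, this holds exactly when $|A(Y)|\ge\theta|Y|$ for every small $Y$. A cell $v\in A(u)$ is *admissible for $u$* if the state is safe after $u$ is made its owner.

**Lemma 4.1.** *In an expanding system, the state with all cells free is safe, and freeing a cell preserves safety. Consider a safe state with at most $q$ owned cells, and a set $P$ of clients with $\theta|P|\le2q$. Then at least $\theta|P|-|T(P)|$ cells are admissible for some member of $P$.*

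*Proof.* The first assertion follows from (1). The second holds because freeing a cell can only enlarge the sets $A(u)$.

Call a small set $Y$ *tight* if $|A(Y)|=\theta|Y|$. By (1), a tight set satisfies $\theta|Y|\ge\frac32\theta|Y|-q$, that is, $\theta|Y|\le2q$. So the union of two tight sets $Y,Y'$ is small. It is also tight, because
$$|A(Y\cup Y')|\le|A(Y)|+|A(Y')|-|A(Y\cap Y')|\le\theta|Y\cup Y'|.$$
Hence the union $Z$ of all tight sets is tight, and $Z\cup P$ is small.

Let $x$ be an optimal solution of $\mathrm{LP}(Z\cup P)$. It gives every client in $Z\cup P$ exactly $\theta$ units. We claim that a cell $v$ is admissible for $u$ whenever $x_{u,v}>0$.

This is clear if $u$ already owns $v$. Otherwise, giving $v$ to $u$ removes at most the element $v$ from $A(Y)$, and does so only when $u\notin Y$. Safety can therefore fail only at a tight set $Y$ with $u\notin Y$ and $v\in A(Y)$. Such a set lies in $Z$, so it draws $\theta|Y|=|A(Y)|$ units from $A(Y)$. It must then draw a full unit from $v$, contradicting $x_{u,v}>0$.

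Finally, $P$ draws $\theta|P|$ units. At most $|T(P)|$ of them come from tokens, and at most one comes from each cell. ∎

### 4.2 Specifying the wiring of a block

Put $C=2^{51}$. A *block* has the following parameters: a length $\ell\ge1$, a multiple $L$ of $8$, and integers $q_0\ge q_1\ge\dots\ge q_\ell$. They must satisfy
$$L\ge\max\{8^\ell,\ \lg(Cq_0/q_\ell)\},\qquad q_{s-1}\ge2^{48\cdot8^\ell}q_s\ \ (2\le s\le\ell),\qquad q_\ell\ge2^\ell L.\tag{2}$$
Let $\Delta_1=L$, and let $\Delta_s=8$ for $s\ge2$. Take sets $V_0,\dots,V_\ell$ with $|V_s|=Cq_s$. A *wiring* is a sequence of maps
$$\varphi_s:V_{s-1}\times[\Delta_s]\to V_s\qquad(1\le s\le\ell).$$

A *word* of length $s$ is a tuple $(a,c_1,\dots,c_s)$ with $a\in V_0$ and $c_i\in[\Delta_i]$. Its *end* in $V_s$ is defined by $\mathrm{end}(a)=a$ and $\mathrm{end}(u,c)=\varphi_s(\mathrm{end}(u),c)$. For each $s\in[\ell]$, define *system $s$* as follows.

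- The clients are the words of length $s-1$, and the cells are the elements of $V_s$.
- $\Gamma(u)=\{\mathrm{end}(u,c):c\in[\Delta_s]\}$, $\ \theta=\Delta_s/2$ and $q=q_s$.
- Each word of length $i\le s-2$ issues $\Delta_{i+1}/8$ tokens of its own. The set $T(u)$ consists of the tokens issued by the proper prefixes of $u$.

**Lemma 4.2.** *If (2) holds, then some wiring makes all $\ell$ systems expanding.*

*Proof.* Choose all values of all the $\varphi_s$ independently and uniformly. Fix $s$ and a nonempty small set $Y$ of words of length $s-1$. For $i\le s-1$, let $Y_i$ be the set of their prefixes of length $i$. Let $Y_s$ be the set of all their one-letter extensions. Put
$$j=|Y_0|,\qquad w=|Y_s|=2\theta|Y|\le8q_s,\qquad E=\sum_{i=0}^{s-1}\Delta_{i+1}|Y_i|=w+8|T(Y)|.$$
Then $E\ge Lj$, every $|Y_i|$ is at most $w$, and $|Y_1|+\dots+|Y_s|\le E$.

**Exposing the wiring.** Declare the words of $Y_0$ *good*. Process the words of $Y_1,\dots,Y_s$ in a fixed order of nondecreasing length. The *parent* of a word is obtained by deleting its last letter. Skip a word if its parent is not good, and otherwise reveal its end. Call it a *collision* if an earlier good word of the same length has the same end, and call it good if not.

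Good parents have distinct ends, so each step reveals a new random value. Give a word of length $i$ the weight $\omega=8^{s-i}$, and put $\zeta=w/(8q_s)\le1$. Conditioned on the past, the word is a collision with probability at most
$$\frac{w}{Cq_i}=\zeta\,2^{-48}\,\frac{q_s}{q_i}\le\zeta\,2^{-48\omega}.$$
For $i<s$, the last step uses the middle condition in (2).

**The probability that $Y$ violates (1).** Every word of $Y_s$ that is not good has a prefix, possibly itself, that is a collision. A collision of weight $\omega$ is a prefix of at most $\omega$ words of $Y_s$. The good words of $Y_s$ have distinct ends in $\Gamma(Y)$. So if $Y$ violates (1), the collisions have total weight greater than
$$w/4+|T(Y)|\ge E/8.$$
Each weight is at most $8^{\ell-1}$, so there are then at least $E/8^\ell\ge j$ collisions. There are at most $2^E$ candidates for the set of collisions. Hence $Y$ violates (1) with probability at most
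$$2^E\,\zeta^j\,2^{-6E}.$$
Using $\lg(Cq_0/q_\ell)\le L$ and $(w/j)^j\le2^w$, we also have
$$\binom{Cq_0}{j}\zeta^j\le\Big(\frac{eCq_0w}{8q_sj}\Big)^j\le2^{Lj}\,2^w\le2^{2E}.$$
The probability is therefore at most $2^{-3E}\big/\binom{Cq_0}{j}$.

**The union bound.** Fix $s$, $j$ and $E$. There are $\binom{Cq_0}{j}$ choices of $Y_0$. The sets $Y_1,\dots,Y_{s-1}$ are then specified by at most $E$ bits, one for each extension of each retained word. Padding with zeros to length $E$ shows that there are at most $2^E$ possibilities. So the triple $(s,j,E)$ contributes at most $2^{-2E}$.

Since $s,j\le E$ and $E\ge8$, the total failure probability is at most $\sum_{E\ge8}E^24^{-E}<1$. ∎

Fix such a wiring.

**Lemma 4.3.** *Suppose that, for every $s$, system $s$ is in a safe state with at most $q_s$ owned cells. Then each $a\in V_0$ begins a word of length $\ell$ whose prefixes $u_0,\dots,u_\ell$ have the following property: for every $s\in[\ell]$, the cell $\mathrm{end}(u_s)$ is admissible for $u_{s-1}$ in system $s$.*

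*Proof.* Put $p_0=1$ and $p_s=2^{s-3}L$ for $s\ge1$, so that $\Delta_sp_{s-1}=4p_s$. Starting from $P_0=\{a\}$, we construct sets $P_s$ of $p_s$ words of length $s$. Each member of $P_s$ will extend some $u\in P_{s-1}$ and end in a cell admissible for $u$.

Suppose $P_0,\dots,P_{s-1}$ have been constructed. In system $s$ we have $\theta|P_{s-1}|=2p_s\le2q_s$ by (2). All prefixes of words in $P_{s-1}$ lie in the earlier sets, so
$$|T(P_{s-1})|\le\sum_{i=0}^{s-2}\frac{\Delta_{i+1}p_i}{8}=\frac12\sum_{i=1}^{s-1}p_i\le\frac{p_s}{2}.$$
Lemma 4.1 supplies at least $p_s$ admissible cells. They give $p_s$ distinct words, which form $P_s$. Any word of $P_\ell$ has the required property. ∎

### 4.3 Selecting the parameters

**Theorem 4.4.** *For all $N\ge2$ and $k\ge2$, we have $\mathrm{wsnb}(N,k)=O\big(kN(N\lg N)^{1/k}\big)$.*

*Proof.* By rounding up and deleting surplus terminals, we may assume that $N$ is a power of two. Put $z=N^{1/k}$. Suppose first that $z\ge z_0$, where $z_0$ is a sufficiently large absolute constant.

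**Parameters.** Let
$$\ell=\min\{k-1,\ \lfloor\tfrac14\lg\lg z\rfloor\},\qquad h=\lceil(k-1)/\ell\rceil,$$
and let $L$ be the least power of two with $L\ge4\ell\lg z$. Cut the stages $1,\dots,k-1$ into $h$ consecutive blocks of at most $\ell$ stages each.

Put $d=(NL^h)^{1/k}$. Choose powers of two $d_1,\dots,d_k\in(d/2,2d)$ with product $NL^h$. Let $b_s=d_s/L$ if $s$ is the first stage of a block, and $b_s=d_s$ otherwise. Then $b_1\cdots b_k=N$. Put $q_s=b_{s+1}\cdots b_k$ for $0\le s\le k-1$.

For large $z_0$ we have
$$8^\ell\le(\lg z)^{3/4},\qquad L\le(\lg z)^2,\qquad z/2\le d_s\le2zL\le z^2.$$
In particular, every $b_s$ is a positive integer. Each block, with its own consecutive $q$'s, satisfies (2) for the following reasons.

- We have $L\ge8^\ell$ and $L\ge51+2\ell\lg z$. The ratio of the first $q$ of a block to its last is at most $z^{2\ell}$.
- At a stage that is not first in its block, $b_s\ge z/2\ge2^{48\cdot8^\ell}$.
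- Every $q_s$ is at least $b_k\ge z/2\ge2^\ell L$.

Wire each block using Lemma 4.2. From now on, $V_s$, $\varphi_s$ and $\Delta_s$ are indexed by the stage number $s$ in the whole network.

**The network.** For $0\le s\le k-1$, divide the outputs into consecutive *windows* of level $s$, each of size $q_s$. Each window $W$ of level $s$ receives its own copy $V_W$ of $V_s$. At level $0$, we designate $N$ of the $CN$ vertices as inputs.

Suppose $W'\subseteq W$ have levels $s$ and $s-1$, respectively. For every $c\in[\Delta_s]$, join each $v\in V_W$ to the copy of $\varphi_s(v,c)$ in $V_{W'}$. For each window $W$ of level $k-1$, join all of $V_W$ to all outputs in $W$.

The depth is $k$. Each level has $CN$ vertices, and the out-degrees at stage $s$ are at most $8d_s$. So the size is at most $16CkNd$.

If $\ell=k-1$, then $h=1$ and $L\le8\lg N$, so $d\le(8N\lg N)^{1/k}$. Otherwise $h\le2k/\ell$ and $\ell\ge\frac18\lg\lg z$, so
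$$d/z=L^{h/k}\le(\lg z)^{4/\ell}\le2^{32}.$$
In both cases the size is as claimed.

**The algorithm.** Each window $W$ of positive level runs its own copy of the reservation system for its stage, with cells $V_W$. To serve $(a,b)$, consider the systems of the windows containing $b$, and traverse the blocks in order. In each block, apply Lemma 4.3 at the current vertex. Follow the resulting word, making $u_{s-1}$ the owner of $\mathrm{end}(u_s)$ at each step. Finish with the edge to $b$. Free a cell when the last path through it departs.

Each system makes at most one admissible assignment per request, so all states remain safe. A window of level $s$ contains $q_s$ outputs, and each active path into it uses one of its cells. Hence it never has more than $q_s$ owned cells, and Lemma 4.3 always applies.

All active paths through a cell enter it from the end of its owner. So every used vertex other than an input has exactly one used incoming edge. The active paths therefore form vertex-disjoint trees rooted at inputs.

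**The case $z<z_0$.** If $N<z_0^2$, use the complete bipartite graph. Otherwise put $k'=\lfloor\lg N/\lg z_0\rfloor$. Then $2\le k'<k$ and $z_0\le N^{1/k'}\le z_0^2$. The construction for depth $k'$ has size $O(k'N)=O(kN)$. ∎

### 4.4 Some immediate consequences

Fixing $k$ recovers the upper bound of [8], now for on-line multicast routing. Taking $k=\lfloor\lg N\rfloor$ recovers the $O(N\log N)$ bound of [6]. Between these extremes, the logarithmic factor disappears early, because $(\lg N)^{1/k}\le2$ once $k\ge\lg\lg N$.

**Corollary 4.5.** *If $k\ge\max\{2,\lg\lg N\}$, then $\mathrm{wsnb}(N,k)=O(kN^{1+1/k})$.*

**Remark 4.6.** As in [6], the wiring is probabilistic and the routing algorithm is not efficient. We have not tried to reduce the constants. Bauwens and Zimand [3] achieve polylogarithmic routing time with the larger size $O(N^{1+1/k}\log^3N)$.

## 5 Analyzing arbitrary networks of given depth

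To show that Theorem 4.4 is tight, we need a lower bound whose constant does not deteriorate with $k$. Fix an RNB network $G$ of depth at most $k$, where $k\ge2$, and write $|G|$ for its size. Until Theorem 5.4, assume that $z=N^{1/k}\ge e^{20}$. Put
$$D=\Big(\frac{N\ln z}{20k}\Big)^{1/k},\qquad\Lambda=kD,\qquad Q=eD^{k-1}.$$
Then $D\ge zk^{-1/k}\ge z/2$. Since $k\le eD^{k-2}$, it follows that
$$\Lambda\le Q\le\frac{N\ln z}{z},\qquad\Lambda Q=\frac{eN\ln z}{20}.\tag{3}$$

### 5.1 Setting up the routing program and its dual

Let $\mathcal M$ be a matching of inputs to outputs. Let $P$ range over the paths of $G$ that join a pair in $\mathcal M$. The routing program and its dual are
$$\max\Big\{\sum_Px_P:\ \sum_{P\ni v}x_P\le1\ \ \forall v,\ \ x\ge0\Big\},\qquad\min\Big\{\sum_vy_v:\ \sum_{v\in P}y_v\ge1\ \ \forall P,\ \ y\ge0\Big\}.$$
Because $G$ is RNB, the primal value is at least $|\mathcal M|$. By weak duality, every dual-feasible solution has value at least $|\mathcal M|$.

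### 5.2 Specifying a family of dual-feasible solutions

Let $\deg v$ be the total degree of $v$. An input–output path is *cheap* if the degrees of its vertices sum to less than $\Lambda$. For an input $a$ and an output $b$, let $H(a,b)$ be the set of second vertices of the cheap $a$–$b$ paths with at least two edges.

A vertex set $S$ *covers* $(a,b)$ if $H(a,b)\subseteq S$ and there is no cheap one-edge path from $a$ to $b$. Let $\nu(S)$ be the size of a largest matching of covered pairs.

**Lemma 5.1.** *For every $S$, we have $\nu(S)\le2|G|/\Lambda+|S|$.*

*Proof.* Take a largest matching of covered pairs, and set $y_v=\deg v/\Lambda+\mathbf 1[v\in S]$. The first term satisfies the constraints of the paths that are not cheap. The second satisfies those of the cheap paths. The objective value is $2|G|/\Lambda+|S|$. ∎

For $1\le\deg v<\Lambda$, put $p_v=\deg v/(e\Lambda)$. Define
$$c(a,b)=\sum_{v\in H(a,b)}\ln(1/p_v).$$
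Each term is at least $1$, so $|H(a,b)|\le c(a,b)$.

**Lemma 5.2.** *For each input $a$, we have $\sum_bc(a,b)\le\Lambda Q$. If either $a$ or $b$ is fixed, then any vertex belongs to at most $Q$ of the sets $H(a,b)$.*

*Proof.* Consider a cheap path $P=(a,v_1,\dots,v_j)$ with $2\le j\le k$. The function $t\mapsto(\Lambda/t)^t$ increases for $t\le\Lambda/e$, and $k\le\Lambda/e$. By the AM–GM inequality, the product of the out-degrees of any $j-1$ vertices of $P$ is at most
$$\Big(\frac{\Lambda}{j-1}\Big)^{j-1}\le\Big(\frac{\Lambda}{k-1}\Big)^{k-1}\le Q.$$

Start a walk at $a$ and follow uniformly random outgoing edges until a sink is reached. The walk follows $P$ with probability $\pi(P)\ge1/(Q\deg v_1)$. Since $t\ln(e\Lambda/t)\le\Lambda$ for $0<t\le\Lambda$, we get
$$\ln(1/p_{v_1})\le\frac{\Lambda}{\deg v_1}\le\Lambda Q\,\pi(P).$$
Summing over $P$ and using $\sum_P\pi(P)\le1$ proves the first assertion.

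A random walk started at $v_1$ follows the rest of $P$ with probability at least $1/Q$. So, for fixed $a$, the vertex $v_1$ lies in $H(a,b)$ for at most $Q$ outputs $b$. For fixed $b$, the relevant inputs are in-neighbors of $v_1$, and there are fewer than $\Lambda\le Q$ of them. ∎

### 5.3 Selecting a good dual-feasible solution

**Lemma 5.3.** *We have $|G|>N\Lambda/20\ge kN(N\ln N)^{1/k}/180$.*

*Proof.* The second inequality holds because $D=(N\ln N/(20k^2))^{1/k}$ and $(20k^2)^{1/k}<9$.

Suppose that $|G|\le N\Lambda/20$. Place each vertex with $1\le\deg v<\Lambda$ in $S$ independently with probability $p_v$. By Lemma 5.1,
$$\mathbb E\,\nu(S)\le\frac N{10}+\frac N{10e}<0.14N.\tag{4}$$

Put $\mu=\frac12\ln z$. Call $(a,b)$ *light* if $c(a,b)\le\mu$ and there is no cheap one-edge path from $a$ to $b$. Fix an input $a$. By Lemma 5.2 and (3), at most $eN/10<0.28N$ outputs fail the first condition. At most $\Lambda<0.02N$ outputs fail the second. Hence there are at least $0.7N^2$ light pairs.

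For a light pair, define
$$\xi_{ab}=\frac{e^{c(a,b)}}{N}\,\mathbf 1[H(a,b)\subseteq S].$$
Then $\mathbb E\,\xi_{ab}=1/N$ and $\xi_{ab}\le e^\mu/N$. For each input or output $t$, let $X_t$ be the sum of $\xi_{ab}$ over the light pairs containing $t$. Thus $\mathbb E X_t\le1$.

Two terms of $X_t$ are independent when their sets $H$ are disjoint. Otherwise their covariance is at most $e^\mu/N^2$. Each of these sets has at most $\mu$ elements, so by Lemma 5.2 it meets at most $\mu Q$ of the sets, itself included. Therefore
$$\operatorname{Var}X_t\le\frac{\mu e^\mu Q}{N}\le\frac{(\ln z)^2}{2\sqrt z}<0.01,$$
and so $\mathbb E\,(X_t-1)^+\le0.1$.

By König's theorem, the bipartite graph of covered pairs has a vertex cover $K$ of size $\nu(S)$. Only covered pairs have $\xi_{ab}>0$, so
$$\sum_{a,b}\xi_{ab}\le\sum_{t\in K}X_t\le\nu(S)+\sum_t(X_t-1)^+.$$
Taking expectations gives $\mathbb E\,\nu(S)\ge0.7N-0.2N$, which contradicts (4). ∎

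**Theorem 5.4.** *For all $N$ and all $2\le k\le\lg N$, with absolute implied constants,*
$$\mathrm{wsnb}(N,k)=\Theta\big(\mathrm{rnb}(N,k)\big)=\Theta\big(k\,N^{1+1/k}(\log N)^{1/k}\big).$$

*Proof.* We have $\mathrm{rnb}(N,k)\le\mathrm{wsnb}(N,k)$, and Theorem 4.4 gives the upper bound. If $N^{1/k}\ge e^{20}$, Lemma 5.3 gives the lower bound.

Otherwise we use Shannon's counting argument [9]. Different bijections are realized by different edge sets, so an RNB network has at least $\lg N!\ge\frac12N\lg N$ edges. In this case
$$k(N\lg N)^{1/k}\le kN^{2/k}\le e^{40}\lg N,$$
so the lower bound holds again. ∎
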